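\documentclass[12pt]{article}
\title{An automaton group of polynomial activity\\ with no coarse embedding into Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
  We construct an explicit automaton of polynomial activity on eight letters whose group has no coarse embedding into Hilbert space.
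  Thus polynomial activity, which implies amenability in degrees at most $2$, does not in general imply even exactness.
  The construction uses no small cancellation theory.
  The obstruction is a rigidity theorem for almost invariant random subsets of the orbit of the zero ray.
\end{abstract}

\section{Introduction}

The finite words over a finite alphabet form a rooted tree.
If $g$ is an automorphism of this tree and $v$ is a word, the \textbf{section} $g_v$ is the automorphism defined by $g(vu)=g(v)g_v(u)$.
An \textbf{automaton group} is a group generated by a finite set of automorphisms that contains all sections of its elements.
The \textbf{activity} of $g$ at level $n$ counts the words of length $n$ with a non-trivial section.
The group has \textbf{degree} $d$ if the activity of each generator is $O(n^d)$.

Sidki \cite{Sidki00,Sidki04} proved that automaton groups of polynomial activity contain no non-abelian free subgroup, and asked whether they are amenable.
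They are in degree $0$ \cite{BKN}, in degree $1$ \cite{AAV1}, and in every degree if the group is contracting (see \cite{MBNZ}).
Amir, Angel and Vir\'ag \cite{AAV2} settled degree $2$ by showing that the relevant Schreier graphs are recurrent and applying the criterion of \cite{JNS}.
From degree $3$ on these graphs can be transient \cite{AV}.

One may hope that some weak form of amenability holds in all degrees.
One of the weakest in common use is the following.
A map $f$ from a finitely generated group, with its word metric, to a Hilbert space is a \textbf{coarse embedding} if it is Lipschitz and $\|f(\gamma)-f(\gamma')\|\to\infty$ as the distance from $\gamma$ to $\gamma'$ tends to infinity.
Such a map exists for every group with the Haagerup property, and for every \textbf{exact} group, that is, every group with Yu's property~A \cite{Yu,Ozawa}.
Exact groups include all amenable groups, and also all linear groups \cite{GHW}.
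This suggests a much weaker version of Sidki's question.

\begin{question}
  Does every automaton group of polynomial activity coarsely embed into Hilbert space?
\end{question}

We show that the answer is no.

\begin{thm}\label{T:main}
  There is an automaton group $\Gamma$ of degree $201$, on an alphabet of eight letters, that has no coarse embedding into Hilbert space.
\end{thm}

Every automaton group of degree $d$ embeds in a mother group of degree $d$ \cite{AAV1}, so we get the following.

\begin{corollary}
  The group $\Gamma$, and the mother group of degree $201$ over a suitable alphabet, are not exact and do not have the Haagerup property.
  In particular they are not amenable.
\end{corollary}

To our knowledge, no automaton group of any activity was known to be non-exact.
The first groups with no coarse embedding into Hilbert space were Gromov's random groups \cite{Gromov}.
Osajda constructed groups containing expanders isometrically \cite{Osajda1}, and residually finite non-exact groups \cite{Osajda2}.
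Arzhantseva and Tessera \cite{AT} obtained further non-embeddable groups as wreath products over such groups.
All of these examples rest on small cancellation over an infinite sequence of graphs, whose labels are found by probabilistic arguments.
The group $\Gamma$ is instead given by a few lines of recursion.
Like every automaton group of polynomial activity, it is residually finite, has no non-abelian free subgroup, and has word problem solvable in time $n(\log n)^{O(1)}$ \cite{Bon}.

We have not tried to lower the degree.
By \cite{AAV2} it cannot be less than $3$, and we do not know whether $3$ is possible.

\subsection{The automaton}

Let $\cX=\{0,1,2,p,q,\kappa,\lambda\}$. Our alphabet is $\cX\cup\{z\}$.
Words are read from left to right, positions are numbered from $0$, and groups act on the left.
A permutation of the alphabet is identified with the automorphism that applies it to the first letter.
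For a letter $x\ne0$ and an automorphism $g$, define $x\cdot g$ and $J_xg$ by
\[
  (x\cdot g)(xu)=x\,g(u),\qquad (J_xg)(0^jxu)=0^jx\,g(u)\quad (j\ge0),
\]
all other words being fixed. Put $Tg=J_2(\lambda\cdot g)$.
These three operations are injective homomorphisms.
Let
\[
  A=\Sym\{0,1,2,p,q\},\qquad R_0=A\cup J_1A,\qquad R=A\cup J_1A\cup J_1J_1A,
\]
\[
  c_1=(0\ \kappa),\quad c_2=(\kappa\ \lambda),\quad b_1=J_2c_1,\quad b_2=J_2c_2,\quad \ell=J_z(0\ 1).
\]
With $D=200$, define
\[
  S=\{b_1,b_2,c_1,c_2\}\cup\bigcup_{t=0}^{D}T^tR\cup\bigcup_{t=0}^{D-1}\lambda\cdot T^tR,
  \qquad G=\langle S\rangle,\qquad \Gamma=\langle S,\ell\rangle .
\]
The sets $S$ and $S\cup\{\ell\}$ are finite, symmetric and closed under taking sections.
Elements of $R$ have at most linear activity, and each application of $T$ raises the degree by one.
So $G$ and $\Gamma$ are automaton groups of degree $D+1$.

Every $g\in G$ satisfies $g(vzu)=g(v)zu$ for $v\in\cX^*$, so $G$ acts faithfully on $\cX^*$.
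Let $\cE$ be the set of infinite words over $\cX$ with finitely many non-zero letters, and let $o=000\ldots$ be the zero ray.
The group $G$ preserves $\cE$.

\subsection{Results for random configurations}

A \textbf{configuration} is a pair $\sigma=(\chi,Z)$ consisting of a colouring $\chi:\cE\to\{1,2\}$ and a function $Z:\cE\to\{0,1\}$.
A \textbf{state} is a Borel probability measure on the compact space of configurations.
The group $G$ acts on configurations by $(g\sigma)(gx)=\sigma(x)$, and hence on states.
We modify two of the generators:
\[
  \tilde b_i\sigma=\begin{cases} b_i\sigma&\text{if }\chi(o)=i,\\ \sigma&\text{otherwise,}\end{cases}
\]
and we set $\tilde s=s$ for all other $s\in S$.
Since $b_i$ fixes $o$, the map $\tilde b_i$ is an involution.
We write $\|\mu-\nu\|=\sup_E|\mu(E)-\nu(E)|$.

\begin{thm}\label{T:rigid}
  There is $\eps>0$ with the following property.
  Let $\mu$ be a state under which the colours are independent and uniform, and suppose that $\|\tilde s\mu-\mu\|\le\eps$ for all $s\in S$. Then
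  \[
    \liminf_{m\to\infty}\mu\big(Z(0^m1o)=1\big)\le\mu\big(Z(o)=1\big)+\tfrac14 .
  \]
\end{thm}

The link with coarse embeddings is that $G$ becomes amenable when either $b_1$ or $b_2$ is removed from $S$.
Colour the vertices of a deep level, and allow $b_i$ only when the vertex on the zero ray has colour $i$.
Then each vertex only ever sees an amenable group of sections.
This lets us average a coarse embedding of $\Gamma$ into a state that violates Theorem~\ref{T:rigid}.
Passing to a lamplighter extension in order to obstruct embeddings is an idea from \cite{AT}.

Theorem~\ref{T:rigid} is proved by passing repeatedly to sections, in the spirit of \cite{BV,Kai}.
A state that is invariant under $R$ up to $L^{-25}$ remains almost invariant under $R_0$ for about $L$ levels along the zero ray.
As a result, the subtrees on which $J_2g$ acts are almost uncorrelated, so rough invariance under $J_2g$ yields much better invariance under $g$.
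The $D$ copies of $T$ accumulate enough of these gains to repeat the argument with $2L$ in place of $L$.

\paragraph{Structure of the paper.}
Section~\ref{sec:colour} reduces Theorem~\ref{T:main} to Theorem~\ref{T:rigid}.
Section~\ref{sec:views} carries almost invariance along the zero ray, and Section~\ref{sec:gain} shows how to improve it.
Section~\ref{sec:renorm} iterates these steps and completes both proofs.
The letter $C$ denotes absolute constants, which may change from line to line.

\section{Amenable subgroups and colourings}\label{sec:colour}

Let $H_1=\langle S\setminus\{b_2\}\rangle$ and $H_2=\langle S\setminus\{b_1\}\rangle$.

\begin{lemma}\label{L:amenable}
  The groups $H_1$ and $H_2$ are amenable.
\end{lemma}

\begin{proof}
  We work in the tree $\cX^*$. Let $\cY\subset\cX$, and let $U$ be an amenable group of automorphisms.
  Consider the automorphisms that fix $\cY^*$ pointwise and, for each $v\in\cY^*$, act on the words $vxu$ with $x\notin\cY$ through an element of $U\wr\Sym(\cX\setminus\cY)$.
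  Let $F(\cY,U)$ be the group of those for which this element takes finitely many values as $v$ varies.
  A finitely generated subgroup of $F(\cY,U)$ embeds in a finite power of the wreath product, so $F(\cY,U)$ is amenable.

  Suppose that $N$ is an amenable group whose elements preserve $\cY^*$ and satisfy $g(vxu)=g(v)xu$ for $v\in\cY^*$ and $x\notin\cY$.
  Then $N$ normalizes $F(\cY,U)$, so $NF(\cY,U)$ is amenable.
  We use two cases:
  \begin{enumerate}[label=(\roman*),nosep]
  \item $\cY=\{0,1,2,p,q\}$ and $N=\langle R\rangle$;
  \item $\cY=\{0,1,2,p,q,\kappa\}$ and $N=\langle R,b_1,c_1\rangle$.
  \end{enumerate}
  In both, $N$ is an automaton group of degree $1$, hence amenable \cite{AAV1}.

  Let $U_t$ be generated by the sets $T^iR$ with $i\le t$ and $\lambda\cdot T^iR$ with $i<t$.
  In case (i) we have $U_0=N$ and $U_t\subset NF(\cY,U_{t-1})$, so every $U_t$ is amenable.
  The group $NF(\cY,U_D)$ contains $\langle U_D,b_2,c_2\rangle$ in case (i), and $\langle U_D,b_1,c_1\rangle$ in case (ii).
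  These two groups are therefore amenable.
  Finally, all first level sections of the generators of $H_i$ lie in $\langle U_D,b_i,c_i\rangle$, so $H_i$ embeds in $\langle U_D,b_i,c_i\rangle\wr\Sym(\cX)$.
\end{proof}

The action of $G$ on $\cE$ is transitive.
Indeed, $0^i0u$ and $0^iyu$ lie in the same orbit for all $y\in\cX$ and $u\in\cE$.
For $i=0$ use $A,c_1,c_2$.
For $i>0$, use induction to write $1$ or $2$ at position $i-1$, apply elements of $J_1A\cup\{b_1,b_2\}$, and erase position $i-1$ again.
Any word in $\cE$ can thus be written from right to left.

For $x\in\cE$, let $\ell_x$ be the automorphism that applies $(0\ 1)$ to the letter following an initial segment $vz$, whenever $v$ is a prefix of $x$.
The $\ell_x$ are distinct commuting involutions, $\ell_o=\ell$, and $g\ell_xg^{-1}=\ell_{gx}$ for $g\in G$.
By transitivity they generate an abelian normal subgroup $\Lambda$ of $\Gamma$.

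\begin{prop}\label{P:state}
  Suppose that $\Gamma$ coarsely embeds into Hilbert space, and let $0<\eps<1$.
  Then there is a state $\mu$ with independent uniform colours such that $\|\tilde s\mu-\mu\|\le\eps$ for all $s\in S$, and
  \[
    \mu\big(Z(o)=1\big)\le\eps,\qquad \liminf_{m\to\infty}\mu\big(Z(0^m1o)=1\big)\ge\tfrac12 .
  \]
\end{prop}

\begin{proof}
  Let $f$ be a coarse embedding for the left invariant word metric.
  By Schoenberg's theorem, the kernel $\Psi(\gamma,\gamma')=\exp(-\tau\|f(\gamma)-f(\gamma')\|^2)$ is positive definite.
  For small $\tau>0$ it satisfies
  \begin{equation}\label{eq:kernel}
    \Psi(\gamma,\gamma)=1,\qquad \Psi(\gamma,\gamma s)\ge1-\eps^2/2,\qquad \Psi(\gamma,\gamma')\le\rho(\gamma^{-1}\gamma')
  \end{equation}
  for all $s\in S\cup\{\ell\}$, where $\rho$ is a function on $\Gamma$ that tends to $0$ at infinity.

  Fix $n\ge1$ and consider colourings $\chi:\cX^n\to\{1,2\}$.
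  For $g\in G$, call $(\chi,g)$ \textbf{admissible} if $g_v\in H_{\chi(v)}$ for all $v\in\cX^n$.
  If $(\chi,g)$ and $(g\chi,g')$ are admissible, then so are $(\chi,g'g)$ and $(g\chi,g^{-1})$.
  Admissible pairs thus define an equivalence relation $\chi\sim g\chi$.
  The only section of a generator at level $n$ that equals $b_i$ is that of $b_i$ at $0^n$.
  Hence $(\chi,s)$ is admissible for $s\in S$, except possibly when $s=b_i$ and $\chi(0^n)\ne i$.

  Fix an equivalence class and a colouring $\chi_0$ in it.
  Let $\Delta$ be the group of $g\in G$ such that $(\chi_0,g)$ is admissible and $g\chi_0=\chi_0$.
  A finite index subgroup of $\Delta$ embeds in $\prod_vH_{\chi_0(v)}$, so $\Lambda\Delta$ is amenable by Lemma~\ref{L:amenable}.
  Averaging the left translates of $\Psi$ with an invariant mean on $\Lambda\Delta$ gives a $\Lambda\Delta$-invariant positive definite kernel $\bar\Psi$ that still satisfies \eqref{eq:kernel}.
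  So there are unit vectors $\xi_\gamma$ with inner products $\bar\Psi$, and a unitary representation $U$ of $\Lambda\Delta$ with $U(\gamma')\xi_\gamma=\xi_{\gamma'\gamma}$.

  For $g\in G$, let $n_g$ be the joint spectral measure of the commuting involutions $U(\ell_x)$ in the vector $\xi_g$.
  We view it as a law of $Z\in\{0,1\}^{\cE}$, the eigenvalue of $U(\ell_x)$ being $(-1)^{Z(x)}$.
  Put $m_g=g^{-1}n_g$. For finite $F\subset\cE$,
  \begin{equation}\label{eq:fourier}
    \int\prod_{x\in F}(-1)^{Z(x)}\,dm_g=\bar\Psi\Big(g,\;g\prod_{x\in F}\ell_x\Big).
  \end{equation}
  So $m_g$ depends only on the coset $\Delta g$. Also, for $s\in S$,
  \[
    \|m_{gs^{-1}}-sm_g\|=\|n_{gs^{-1}}-n_g\|\le\|\xi_{gs^{-1}}-\xi_g\|\le\eps .
  \]
  If $\chi=g\chi_0$ with $(\chi_0,g)$ admissible, set $m^\chi=m_{g^{-1}}$.
  This does not depend on the choice of $g$, and $\|m^{s\chi}-sm^\chi\|\le\eps$ whenever $(\chi,s)$ is admissible.

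  Do this in every class.
  Choose $\chi$ uniformly, choose $Z$ with law $m^\chi$, and give each $x\in\cE$ the colour of its prefix of length $n$.
  The resulting state $\mu^{(n)}$ satisfies $\|\tilde s\mu^{(n)}-\mu^{(n)}\|\le\eps$, because each $\tilde s$ permutes the colourings of $\cX^n$.
  By \eqref{eq:kernel} and \eqref{eq:fourier},
  \[
    \mu^{(n)}\big(Z(o)=1\big)\le\eps,\qquad \mu^{(n)}\big(Z(x)=1\big)\ge\tfrac12\big(1-\rho(\ell_x)\big).
  \]
  Let $\mu$ be a weak limit point of $\mu^{(n)}$.
  All these bounds pass to $\mu$, since the maps $\tilde s$ are continuous and total variation is lower semicontinuous.
  Distinct points of $\cE$ have distinct prefixes of length $n$ for large $n$, so the colours under $\mu$ are independent and uniform.
\end{proof}

\section{Views along the tree}\label{sec:views}

Besides total variation we use the Hellinger distance $h(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_2$.
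We have $h(\mu,\nu)^2/2\le\|\mu-\nu\|\le h(\mu,\nu)$, and neither distance increases under measurable maps.
Let $P,P'$ be two laws of a pair $(\omega,\sigma)$, with first marginals $\bar P,\bar P'$ and conditional laws $P^\omega,P'^\omega$. Then
\begin{equation}\label{eq:cond}
  \begin{aligned}
  \int h(P^\omega,P'^\omega)^2\,d(\bar P\wedge\bar P')&\le h(P,P')^2,\\
  \int\|P^\omega-P'^\omega\|\,d\bar P&\le2\|P-P'\| .
  \end{aligned}
\end{equation}
The first bound follows from $h(P,P')^2=h(\bar P,\bar P')^2+\int h(P^\omega,P'^\omega)^2\sqrt{d\bar P\,d\bar P'}$, and the second from the triangle inequality.
If $\bar P=\bar P'$, the two integrals equal $h(P,P')^2$ and $\|P-P'\|$.

For a configuration $\sigma$ and $v\in\cX^*$, let $\sigma_v$ be the configuration $x\mapsto\sigma(vx)$.
Let $\pi_0,\pi_1,\dots$ be independent uniform elements of $\{p,q\}$, independent of everything else. We call them \textbf{coins}.
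A \textbf{pattern} is a finite word $v$ over $\{0,1,*\}$.
We read it as a random vertex of the tree, replacing a $*$ at position $i$ by $\pi_i$.
The \textbf{record} $W(v)$ lists, for each $i<|v|$, the coin $\pi_i$ and, if $\pi_i=q$, the configuration $\sigma_{v_0\dots v_{i-1}p}$.
The \textbf{view} along $v$ is $V(v)=(W(v),\sigma_v)$.
Views along patterns of the same length take values in the same space.

The first lemma is the usual solution of the Chinese rings puzzle.

\begin{lemma}\label{L:move}
  Fix the coins and a pattern $u$ of length $n$.
  There is a product $g$ of fewer than $2^{n+1}$ elements of $R_0$ such that, for every $\sigma$, the view of $g\sigma$ along $u$ equals the view of $\sigma$ along $0^n$, and $(g\sigma)_2=\sigma_2$.
\end{lemma}

\begin{proof}
  A move changes the letter at position $i$ of a pattern. It is allowed if $i=0$ or the preceding letters are $0^{i-1}1$.
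  It is performed by $a$ or $J_1a$ respectively, where $a$ transposes two of the letters $0,1,\pi_i$.
  If $\pi_i=q$ then $a$ fixes $p$.
  So this generator maps each vertex used in the old view to the corresponding vertex of the new view, with trivial section.
  It also fixes the subtree at the vertex $2$ pointwise.

  If the letters before position $i$ are all $0$, we can change position $i$ by writing $1$ at position $i-1$, making one move, and erasing that $1$.
  By induction this takes $2^{i+1}-1$ moves.
  Now write $u$ from right to left.
\end{proof}

The second lemma explains the choice of records.
It is a version of the pinning argument of Montanari \cite{Mon} and of Raghavendra and Tan \cite{RT}.
We write $I$ for mutual information, with natural logarithms.

\begin{lemma}\label{L:decay}
  Let $v$ be a pattern, $\sigma$ a random configuration and $\beta$ a random bit.
  Suppose that the coins $\pi_i$ with $i\ge|v|$ are independent of $(\beta,\sigma,\pi_0,\dots,\pi_{|v|-1})$. Then
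  \[
    I\big(\beta;\sigma_{v*^n}\mid W(v*^n)\big)\le2^{-n}\log2 .
  \]
\end{lemma}

\begin{proof}
  Call the left side $I_n$, so that $I_0\le\log 2$. Let $u=v*^n$ and $W=W(u)$.
  By conditioning on the next coin and using the chain rule,
  \begin{align*}
    I_{n+1}&=\tfrac12I(\beta;\sigma_{up}\mid W)+\tfrac12I(\beta;\sigma_{uq}\mid W,\sigma_{up})\\
    &=\tfrac12I(\beta;\sigma_{up},\sigma_{uq}\mid W)\le\tfrac12I_n .\qedhere
  \end{align*}
\end{proof}

From now on $L=2^l$ is a large power of two, and
\[
  k=10l+1,\qquad \cJ_L=\{0,k,2k,\dots,(L-1)k\}.
\]
Let $\sigma$ have law $\mu$.
Denote by $\mu_j$, $\varphi_j$ and $\psi_j$ the conditional laws of $\sigma$, $\sigma_{0^j}$ and $\sigma_{0^j2}$ given $W(0^j)$.
These are random states. Put
\[
  a_j=\max_{s\in R_0}\|s\varphi_j-\varphi_j\| .
\]
The maps $J_1g$, $J_2g$ and $\tilde b_i$ leave $W(0^j)$ unchanged.
For any such map $s$, the equality case of \eqref{eq:cond} gives
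\begin{equation}\label{eq:mart}
  \E\|s\mu_j-\mu_j\|=\|s\mu-\mu\|,\qquad \E\,h(s\mu_j,\mu_j)^2=h(s\mu,\mu)^2 .
\end{equation}

\begin{prop}\label{P:transport}
  If $h(s\mu,\mu)\le L^{-25}$ for all $s\in R$, then $\E a_j\le CL^{-3}$ for all $j\in\cJ_L$.
\end{prop}

\begin{proof}
  Let $P_v$ and $\bar P_v$ be the laws of $V(v)$ and $W(v)$, and let $P_v^\omega$ be the law of $\sigma_v$ given $W(v)=\omega$.
  If $|u|=|u'|$, and $w$ is either empty or of the form $0^i1$, then
  \begin{equation}\label{eq:side}
    h(P_{wu},P_{wu'})\le2^{|u|+2}L^{-25}.
  \end{equation}
  For empty $w$ this follows from Lemma~\ref{L:move}, after conditioning on the coins.
  For $w=0^i1$, apply that lemma with the coins shifted by $|w|$, and use $J_1g$ in place of $g$.
  This element acts as $g$ on $\sigma_w$ and leaves $W(w)$ unchanged, and $J_1R_0\subset R$.

  Consider the patterns $O=0^k$ and $B=1*^{k-1}$.
  Let $u_n=O^n$ and $v_{n+1}=u_nB$, with $v_0$ empty. By \eqref{eq:side},
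  \begin{equation}\label{eq:OB}
    h(P_{v_nO},P_{v_nB})\le2^{2k+1}L^{-25}=8L^{-5}.
  \end{equation}
  We compare $u_{n+1}$ with $v_{n+1}$ along the chain $u_nO,\ v_nO,\ v_nB,\ u_nB$.

  \medskip\noindent\emph{A common part of the records.}
  We define measures $Q_n\le\bar P_{u_n}\wedge\bar P_{v_n}$, starting from the unit mass $Q_0$.
  Given a record $\omega$ of length $nk$, write $\alpha=P_{u_n}^\omega$ and $\alpha'=P_{v_n}^\omega$.
  Let $\alpha_O$ and $\bar\alpha_O$ be the laws of the view and the record along $O$ of a configuration with law $\alpha$, and similarly for $\alpha'$ and $B$. Set
  \[
    Q_{n+1}(d\omega,d\omega')=Q_n(d\omega)\,\big(\bar\alpha_O\wedge\bar\alpha'_O\wedge\bar\alpha'_B\wedge\bar\alpha_B\big)(d\omega').
  \]
  This measure is dominated by the law of the record along each of the four patterns in the chain. Let
  \[
    d_n(v,v')^2=\int h(P_v^\omega,P_{v'}^\omega)^2\,dQ_n,\qquad e_n=d_n(u_n,v_n),
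  \]
  and note that $e_0=0$.

  \medskip\noindent\emph{The conditional laws stay close.}
  By \eqref{eq:cond} and \eqref{eq:OB},
  \[
    d_{n+1}(u_nO,v_nO)^2\le\int h(\alpha_O,\alpha'_O)^2\,dQ_n\le e_n^2,\qquad d_{n+1}(v_nO,v_nB)\le8L^{-5}.
  \]
  For the last link, fix $\omega$.
  Sample a configuration from $\alpha$ or $\alpha'$ according to a fair bit $\beta$.
  Let $M^{\omega'}$ be the law of $\sigma_B$ given $W(B)=\omega'$ in this experiment.
  Relative entropy is at least $h^2$, so Lemma~\ref{L:decay} gives
  \begin{align*}
    2^{-10l}\log2&\ge\frac12\int\Big(h(\alpha_B^{\omega'},M^{\omega'})^2+h({\alpha'_B}^{\omega'},M^{\omega'})^2\Big)\,d(\bar\alpha_B\wedge\bar\alpha'_B)\\
    &\ge\frac14\int h(\alpha_B^{\omega'},{\alpha'_B}^{\omega'})^2\,d(\bar\alpha_B\wedge\bar\alpha'_B).
  \end{align*}
  Hence $d_{n+1}(v_nB,u_nB)\le2L^{-5}$.
  With $\eta=10L^{-5}$, the triangle inequality gives $e_{n+1}\le e_n+\eta$, so $e_n\le n\eta$.

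  \medskip\noindent\emph{Little mass is lost.}
  The mass of $\bar\alpha_O\wedge\bar\alpha'_O\wedge\bar\alpha'_B\wedge\bar\alpha_B$ falls short of $1$ by at most
  \[
    \|\bar\alpha_O-\bar\alpha'_O\|+\|\bar\alpha'_O-\bar\alpha'_B\|+\|\bar\alpha'_B-\bar\alpha_B\|\le2h(\alpha,\alpha')+\|\alpha'_O-\alpha'_B\| .
  \]
  The $Q_n$-integral of the right side is at most $2e_n+\|P_{v_nO}-P_{v_nB}\|\le(2n+1)\eta$.
  So $Q_n$ has mass at least $1-n^2\eta$, and for $n\le L$,
  \[
    \|P_{u_n}-P_{v_n}\|\le n^2\eta+e_n\le20L^{-3}.
  \]

  \medskip\noindent\emph{Conclusion.}
  The case $j=0$ is immediate, so let $j=nk>0$.
  By the last bound and \eqref{eq:side}, $P_{0^j}$ is within $CL^{-3}$ of $P_v$, where $v=u_{n-1}10^{k-2}1$.
  For $a\in A$, the generator $J_1J_1a$ leaves $W(v)$ unchanged and acts as $a$ on $\sigma_v$.
  Therefore applying $a$ to the last coordinate changes $P_v$ by at most $L^{-25}$, and $P_{0^j}$ by at most $CL^{-3}$.
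  This says that $\E\|a\varphi_j-\varphi_j\|\le CL^{-3}$.
  An element $s\in J_1A$ acts as $s$ on $\sigma_{0^j}$, so $\E\|s\varphi_j-\varphi_j\|\le L^{-25}$ by \eqref{eq:mart}.
\end{proof}

\section{Improving almost invariance}\label{sec:gain}

The automorphism $J_2g$ applies $g$ to all the configurations $\sigma_{0^j2}$ at once.
We show that if it does not move the state almost entirely, then $g$ moves a typical $\psi_j$ very little.

\begin{prop}\label{P:gain}
  If $h(s\mu,\mu)\le L^{-25}$ for all $s\in R$, then for every $g\in G$,
  \[
    \frac1L\sum_{j\in\cJ_L}\E\Big[\big(1-\|(J_2g)\mu_j-\mu_j\|\big)\,\|g\psi_j-\psi_j\|\Big]\le CL^{-1/2}.
  \]
\end{prop}

\begin{proof}
  For $j\in\cJ_L$, let $\beta_j$ be any $\{0,1\}$-valued measurable function of $(W(0^j),\sigma_{0^j2})$, and let $m_j=\E[\beta_j\mid W(0^j)]$.
  We first show that
  \begin{equation}\label{eq:LLN}
    \E\Big|\sum_{j\in\cJ_L}(\beta_j-m_j)\Big|\le C\sqrt L .
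  \end{equation}
  Fix $i<j$ in $\cJ_L$. Let $v=0^i*^{2l}$ and $u=0^{i+2l}$, so that $|u|\le j$.
  Put $r(\omega)=\P(\beta_i=1\mid W(v)=\omega)$.
  By Lemma~\ref{L:decay} and Pinsker's inequality,
  \[
    \Big|\E\big[\big(\beta_i-r(W(v))\big)\,Y(V(v))\big]\Big|\le1/L
  \]
  for every measurable function $Y$ with $|Y|\le1$.

  Condition on $W(0^i)$ and the coins, and apply Lemma~\ref{L:move} to $\sigma_{0^i}$, whose law is $\varphi_i$.
  The element given by that lemma does not affect $\beta_i$.
  So the laws of $(\beta_i,V(v))$ and $(\beta_i,V(u))$ differ by at most $2^{2l+1}\E a_i$, which is at most $C/L$ by Proposition~\ref{P:transport}.
  The last display thus holds with $u$ in place of $v$ and $C/L$ on the right.

  Take $Y(V(u))=\E[\beta_j-m_j\mid V(u)]$.
  The variable $\beta_j-m_j$ is a function of $V(u)$ and of later coins, and these coins are independent of $(\beta_i,V(u))$.
  Also $\E[Y(V(u))\mid W(u)]=0$, and $m_i$ is a function of $W(u)$. Hence
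  \[
    \E\big[(\beta_i-m_i)(\beta_j-m_j)\big]=\E\big[\big(\beta_i-r(W(u))\big)\,Y(V(u))\big]\le C/L .
  \]
  The sum in \eqref{eq:LLN} therefore has second moment at most $CL$, which proves \eqref{eq:LLN}.

  Now let $m_j'=\E[\beta_j(W(0^j),g\sigma_{0^j2})\mid W(0^j)]$.
  By the Hahn decomposition we can choose $\beta_j$ so that $m_j-m_j'=\|g\psi_j-\psi_j\|$.
  Applied to the bits $\beta_j(W(0^j),g\sigma_{0^j2})$, the bound \eqref{eq:LLN} says that $|\sum_j(\beta_j-m'_j)|$ has mean at most $C\sqrt L$ when the configuration has law $(J_2g)\mu$.
  Let $Q$ be the product of $\mu\wedge(J_2g)\mu$ with the law of the coins. Then
  \[
    \int\sum_j(m_j-m_j')\,dQ\le\int\Big|\sum_j(\beta_j-m_j)\Big|\,dQ+\int\Big|\sum_j(\beta_j-m'_j)\Big|\,dQ\le C\sqrt L .
  \]
  The image of $Q$ under $W(0^j)$ has density $1-\|(J_2g)\mu_j-\mu_j\|$ with respect to the law of $W(0^j)$. This proves the proposition.
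\end{proof}

We will apply this with $g$ a long random word.
The next lemma passes between invariance under such words and invariance under generators.
The proof of its first part is Hoffmann-J{\o}rgensen's argument \cite{HJ}.

\begin{lemma}\label{L:walk}
  Fix $t\le D$ and $n\ge1$.
  Let $X_n$ be the random walk whose steps are trivial with probability $1/2$, and otherwise uniform in $T^tR$. Let $\nu$ be a state.
  \begin{enumerate}[label=(\alph*),nosep]
  \item If $h(s\nu,\nu)\le\delta$ for all $s\in T^tR$, then $\P\big(h(X_n\nu,\nu)>1/4\big)\le C(n\delta^2)^8$.
  \item If $\E\,h(X_n\nu,\nu)^2\le\rho\le1$, then there is a state $\nu'$ with $h(\nu',\nu)^2\le C\rho$ and $h(s\nu',\nu')^2\le C\rho/n$ for all $s\in T^tR$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take a $G$-quasi-invariant measure with respect to which $\nu$ has a density, and let $\xi$ be the square root of that density.
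  In the associated unitary representation of $G$ we have $h(g\nu,\nu)=\|g\xi-\xi\|$. Call this $d(g)$.
  The function $d$ is symmetric and subadditive.
  The Markov operator $M$ of the walk satisfies $0\le M\le1$, and
  \[
    \E\,d(X_m)^2=2\langle(1-M^m)\xi,\xi\rangle,\qquad
    \langle(1-M)\zeta,\zeta\rangle=\frac1{4|R|}\sum_{s\in T^tR}\|s\zeta-\zeta\|^2 .
  \]

  (a) Since $1-x^m\le m(1-x)$ on $[0,1]$, we have $\E\,d(X_m)^2\le m\delta^2$. Let $u=1/64$.
  We may assume that $n\delta^2$ is so small that $\delta\le u$ and $\P(d(X_m)>u/2)\le1/2$ for all $m\le n$.
  Let $\tau$ be the first time that $d(X_m)>u$. By the Markov property,
  \[
    \P(\tau\le n)\le2\,\P\big(d(X_n)>u/2\big)\le Cn\delta^2 .
  \]
  Restart the walk at time $\tau$, and repeat.
  The increment over each stage has $d\le2u$.
  So $d(X_n)>1/4=16u$ forces eight independent stages to end within $n$ steps each.

  (b) Let $\zeta=M^n\xi$, a non-negative function.
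  On $[0,1]$ we have $(1-x^n)^2\le1-x^n$ and $(1-x)x^{2n}\le(1-x^n)/n$.
  Hence $\|\zeta-\xi\|^2\le\rho/2$ and $\langle(1-M)\zeta,\zeta\rangle\le\rho/(2n)$.
  In particular $\|\zeta\|\ge1/4$. Let $\nu'$ have density $\zeta^2/\|\zeta\|^2$.
\end{proof}

\section{Renormalization}\label{sec:renorm}

Put $\delta_t(L)=L^{-(D-t)/8}$, so that $\delta_0(L)=L^{-25}$ and $\delta_D(L)=1$.
A state $\mu$ is \textbf{$L$-good} if there are states $\nu_0=\mu,\nu_1,\dots,\nu_{D-1}$ with
\[
  \|\nu_t-\mu\|\le L^{-1/16},\qquad h(s\nu_t,\nu_t)\le\delta_t(L)\quad\text{for all }s\in T^tR .
\]
Propositions~\ref{P:transport} and~\ref{P:gain} apply to every $L$-good state.

The colours, and the generators in $S_*=\{b_1,b_2\}\cup T^DR$, are controlled by a potential.
Let $\Bad_L$ be the following event: for some $j,n\ge0$ with $4^n\ge L^2+j$, one of the two colours occupies less than $2/5$ of the points $0^jyo$ with $y\in\{0,1\}^n$.
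Define
\[
  \Phi_L(\mu)=20\Big(\mu(\Bad_L)+\sum_{s\in S_*}\|\tilde s\mu-\mu\|\Big).
\]
This function is $C$-Lipschitz in total variation.

For $j\in\cJ_L$, let $\theta_j$ be the conditional law of $\sigma_{0^{j+2}}$ given $W(0^j)$.
For large $L$,
\begin{equation}\label{eq:potential}
  \E\,\Phi_L(\mu_j)=\Phi_L(\mu),\qquad \Phi_{2L}(\theta_j)\le\Phi_L(\mu_j).
\end{equation}
The equality follows from \eqref{eq:mart}.
For the inequality, note that the map $\sigma\mapsto\sigma_{0^{j+2}}$ commutes with $\tilde s$ for $s\in S_*$.
Moreover $j+2\le3L^2$, so $\sigma_{0^{j+2}}\in\Bad_{2L}$ implies $\sigma\in\Bad_L$.

\begin{prop}\label{P:step}
  Let $L$ be large enough, let $\mu$ be $L$-good, and let $j$ be uniform in $\cJ_L$ and independent of everything else.
  Outside an event of probability at most $CL^{-1/16}$, either $\Phi_L(\mu_j)\ge1$, or $\theta_j$ is within $CL^{-1/16}$ of a $2L$-good state in total variation.
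\end{prop}

\begin{proof}
  Call an event negligible if its probability is at most $CL^{-1/16}$.
  We work on the event $\Phi_L(\mu_j)<1$, and discard a bounded number of negligible events.
  By Proposition~\ref{P:transport} we may assume that $a_j\le L^{-2}$.
  Let $\vartheta_j$ be the conditional law of $\sigma_{0^j2\lambda}$ given $W(0^j)$.

  \medskip\noindent\emph{Step 1: $\theta_j$ is close to $\vartheta_j$.}
  Fix a colour $i$.
  Since $\mu_j(\Bad_L)<1/20$ and $4^{l+1}\ge L^2+j$, the average of $\varphi_j(\chi(yo)=i)$ over $y\in\{0,1\}^{l+1}$ is at least $0.38$.
  By Lemma~\ref{L:move}, each term is within $2^{l+2}a_j\le4/L$ of $\varphi_j(\chi(o)=i)$.
  So $\mu_j(\chi(o)=i)\ge0.3$.
  The event $\chi(o)=i$ is invariant under $b_i$, and $b_i=\tilde b_i$ on it. Therefore
  \[
    1-\|b_i\mu_j-\mu_j\|\ge\mu_j\big(\chi(o)=i\big)-\|\tilde b_i\mu_j-\mu_j\|\ge\tfrac14 .
  \]
  Apply Proposition~\ref{P:gain} with $g=c_i$, and then Markov's inequality.
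  Outside a negligible event, $\|c_i\psi_j-\psi_j\|\le L^{-7/16}$ for $i=1,2$.
  Now use $(0\ 2)\in A$ to compare $\sigma_{0^j00}$ with $\sigma_{0^j20}$, and $(0\ \lambda)=c_1c_2c_1$ to compare $\sigma_{0^j20}$ with $\sigma_{0^j2\lambda}$. This gives
  \begin{equation}\label{eq:close}
    \|\theta_j-\vartheta_j\|\le a_j+3L^{-7/16}.
  \end{equation}

  \medskip\noindent\emph{Step 2: long words do not move $\mu_j$ too far.}
  Fix $0\le t<D$, and put $\delta=\delta_{t+1}(L)$ and $n=\lceil\delta^{-2}L^{-1/8}\rceil$.
  Let $X$ be an independent copy of the walk of Lemma~\ref{L:walk} on $T^tR$ at time $n$.
  Then $TX$ is the same walk on $T^{t+1}R$.
  Write $\P_X$ and $\E_X$ for averages over $X$ alone.
  We claim that, outside a negligible event,
  \begin{equation}\label{eq:overlap}
    \P_X\big(\|(TX)\mu_j-\mu_j\|>\tfrac12\big)\le CL^{-1/2}.
  \end{equation}
  If $t=D-1$ then $n=1$ and $TX\in S_*$, so the claim follows from $\Phi_L(\mu_j)<1$.

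  If $t<D-1$, disintegrate $\nu_{t+1}$ over the record along $0^j$, and let $\nu$ be its conditional law at the observed record $W(0^j)$.
  By \eqref{eq:cond} we have $\E\|\nu-\mu_j\|\le2L^{-1/16}$, so we may assume that $\|\nu-\mu_j\|\le1/8$.
  We may also assume that
  \[
    h(s\nu,\nu)^2\le\delta^2L^{1/16}\qquad\text{for all }s\in T^{t+1}R .
  \]
  Indeed, by \eqref{eq:mart} and Markov's inequality this fails with probability at most $CL^{-1/16}$ when the record is sampled from $\nu_{t+1}$, and $\|\nu_{t+1}-\mu\|\le L^{-1/16}$.
  Since $\delta\le L^{-1/8}$, we have $n\delta^2L^{1/16}\le2L^{-1/16}$.
  Lemma~\ref{L:walk}(a) gives $\P_X\big(h((TX)\nu,\nu)>1/4\big)\le CL^{-1/2}$, and \eqref{eq:overlap} follows.

  \medskip\noindent\emph{Step 3: $\vartheta_j$ is close to a $2L$-good state.}
  Let $\mathcal A$ be the event that \eqref{eq:overlap} holds. It does not depend on $X$.
  For $g=\lambda\cdot X$ we have $J_2g=TX$ and $\|X\vartheta_j-\vartheta_j\|\le\|g\psi_j-\psi_j\|$.
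  Averaging Proposition~\ref{P:gain} over $X$ therefore gives
  \[
    \E\big[\mathbf 1_{\mathcal A}\,\E_X\|X\vartheta_j-\vartheta_j\|\big]\le CL^{-1/2}.
  \]
  So, outside a negligible event, $\E_X\,h(X\vartheta_j,\vartheta_j)^2\le L^{-7/16}$.
  By Lemma~\ref{L:walk}(b) there is a state $\nu'_t$ with $\|\nu'_t-\vartheta_j\|\le CL^{-7/32}$ such that, for all $s\in T^tR$,
  \[
    h(s\nu'_t,\nu'_t)^2\le CL^{-7/16}\,\delta^2L^{1/8}=CL^{-1/16}\delta_t(L)^2 .
  \]
  For large $L$ the right side is at most $\delta_t(2L)^2$.
  Do this for every $t<D$.
  Then $\|\nu_t'-\nu_0'\|\le CL^{-7/32}\le(2L)^{-1/16}$, so $\nu'_0$ is $2L$-good.
  By \eqref{eq:close} it is within $CL^{-1/16}$ of $\theta_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}]
  Define functions with values in $[-1,1]$ by
  \[
    f_{0,L}(\sigma)=Z(1o)-Z(o),\qquad f_{K,L}(\sigma)=\frac1L\sum_{j\in\cJ_L}f_{K-1,2L}(\sigma_{0^{j+2}}).
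  \]
  Thus $f_{K,L}$ is an average of functions $Z(0^m1o)-Z(o)$ with $m\ge2K$.
  We claim that there is a constant $C_1\ge1$ such that, for all $K$, all large $L$ and all $L$-good states $\mu$,
  \begin{equation}\label{eq:induction}
    \int f_{K,L}\,d\mu\le\Phi_L(\mu)+C_1L^{-1/16}.
  \end{equation}
  For $K=0$ the left side is at most $\|(0\ 1)\mu-\mu\|\le L^{-25}$.

  For $K>0$ the left side equals $\E\int f_{K-1,2L}\,d\theta_j$, with $j$ as in Proposition~\ref{P:step}.
  Outside the exceptional event of that proposition,
  \[
    \int f_{K-1,2L}\,d\theta_j\le\Phi_L(\mu_j)+C_1(2L)^{-1/16}+CL^{-1/16}.
  \]
  This is trivial if $\Phi_L(\mu_j)\ge1$.
  Otherwise it follows from the induction hypothesis for a $2L$-good state near $\theta_j$, the Lipschitz property of $\Phi_{2L}$, and \eqref{eq:potential}.
  On the exceptional event the integral is at most $1$.
  Taking expectations and using \eqref{eq:potential} again,
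  \[
    \int f_{K,L}\,d\mu\le\Phi_L(\mu)+\big(2^{-1/16}C_1+C\big)L^{-1/16}.
  \]
  Here $C$ does not depend on $C_1$ or $K$, so \eqref{eq:induction} follows if $C_1$ is large enough.

  For independent uniform colours, Hoeffding's inequality bounds the probability of $\Bad_L$ by $\sum_{n\ge l}2\cdot4^n\exp(-2^n/50)$, which tends to $0$.
  Fix a large $L$ for which $20$ times this bound, plus $C_1L^{-1/16}$, is at most $1/8$.
  Then choose $\eps$ with $\sqrt{2\eps}\le L^{-25}$ and $20|S_*|\eps\le1/8$.
  A state $\mu$ as in the theorem is $L$-good, with $\nu_t=\mu$ for all $t$.
  So \eqref{eq:induction} gives $\int f_{K,L}\,d\mu\le1/4$ for every $K$.
  Hence for every $K$ there is $m\ge2K$ with $\mu(Z(0^m1o)=1)\le\mu(Z(o)=1)+1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
  Take $\eps<1/4$ as in Theorem~\ref{T:rigid}.
  If $\Gamma$ coarsely embedded into Hilbert space, then Theorem~\ref{T:rigid} would apply to the state of Proposition~\ref{P:state} and give $1/2\le\eps+1/4$, a contradiction.
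\end{proof}

\end{document}
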